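\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\bC{{\mathbf C}}\def\bQ{{\mathbf Q}}\def\bR{{\mathbf R}}\def\bZ{{\mathbf Z}}
\def\be{{\mathbf e}}
\def\cC{{\mathcal C}}\def\cF{{\mathcal F}}\def\cM{{\mathcal M}}
\def\cP{{\mathcal P}}\def\cS{{\mathcal S}}\def\cU{{\mathcal U}}
\def\KKK{{\mathrm{K3}}}\def\Kum{{\mathrm{Kum}}}
\def\CH{\operatorname{CH}}\def\SC{\operatorname{SC}}\def\Pic{\operatorname{Pic}}
\def\Mon{\operatorname{Mon}}\def\Sp{\operatorname{Sp}}\def\tr{\operatorname{tr}}
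\def\rk{\operatorname{rk}}\def\dist{\operatorname{dist}}\def\Im{\operatorname{Im}}
\def\tL{{\widetilde\Lambda}}\def\tm{{\widetilde m}}
\def\inner#1{\left<{#1}\right>}

\title[The period map in large dimension]{The image of the period map for polarized hyperkähler manifolds of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the moduli spaces of polarized hyperkähler manifolds of $\KKK^{[m]}$-type or $\Kum_m$-type when the square $2n$ of the polarization is fixed and $m$ is large. We prove that every connected component is quasi-affine, so that all complete families are isotrivial. We also find a stability phenomenon: in each codimension, the special cycles span a subspace of the Chow group whose dimension is bounded independently of $m$. When the divisibility is $1$ and $n$ is $1$ or a prime, the rational Picard group is eventually constant, and we compute it. The proofs rest on a structure theorem for vector-valued Siegel modular forms of large index, which we deduce from Hardy's uncertainty principle.
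\end{abstract}
\maketitle

\section{Introduction}\label{sec:introduction}

A compact Kähler manifold is called \emph{hyperkähler} if it is simply connected and its holomorphic $2$-forms are the multiples of one symplectic form. In dimension $2m>10$, two deformation types are known: the $\KKK^{[m]}$-type, represented by Hilbert schemes of points on K3 surfaces, and the $\Kum_m$-type, represented by generalized Kummer varieties. A \emph{polarization} is a primitive ample class. Its basic invariants are its square $2n$ and its divisibility for the Beauville--Bogomolov--Fujiki form.

Let $\cM_\tau$ be a connected component of a moduli space of polarized manifolds of one of these types. By the Torelli theorem of Verbitsky and Markman \cite{Markman}, the period map
\[
\wp_\tau\colon\cM_\tau\lhook\joinrel\longrightarrow\cP_\tau
\]
is an open immersion into an orthogonal modular variety, of dimension $20$ or $4$. The complement of its image is a union of Heegner divisors, which we call the \emph{walls}. They were listed by Debarre--Macrì \cite{DM1} for the $\KKK^{[2]}$-type and by Song \cite{Song} for all $m$, using the descriptions of the ample cone in \cite{BM,BHT,Mongardi,Yoshioka}.

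The variety $\cP_\tau$ is well understood. Its Baily--Borel boundary has dimension $1$, so it is covered by complete curves and carries no non-constant regular function. Its Picard group was determined by Borcherds, Bruinier, and Bergeron--Li--Millson--Moeglin \cite{Borcherds:GKZ,Bruinier,Bruinier:rank,BLMM}. For fixed $n$ and divisibility $1$, the rank grows linearly with $m$.

One would like to know how much of this geometry survives when the walls are removed, that is, what kind of variety $\cM_\tau$ is. The list of walls does not answer this question, because the linear relations among them are unknown. For K3 surfaces of degree $2$, Borcherds--Katzarkov--Pantev--Shepherd-Barron \cite{BKPS} used an automorphic form vanishing only on the walls to show that complete families are isotrivial. In the other direction, Debarre--Macrì \cite{DM2} constructed complete curves in some of the spaces $\cM_\tau$, for both types and for every $m$.

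In this paper we fix $n$ and let the dimension grow. We prove the following results.
\begin{itemize}
\item For $m$ large, the Hodge line bundle of $\cM_\tau$ is torsion and $\cM_\tau$ is \emph{quasi-affine} (Theorem~\ref{thm:quasiaffine}). This holds for both types, for all divisibilities, and for all connected components.
\item In each codimension $g$, the special cycles span a subspace of $\CH^g(\cM_\tau)_\bQ$ of dimension \emph{bounded independently of $m$}. The reason is that their classes become quasi-polynomial functions of their degrees with respect to the Mukai vector (Theorem~\ref{thm:cycles}). In particular, the Picard number of $\cM_\tau$ is bounded. For the $\KKK^{[m]}$-type, so is the number of independent Hodge classes in degrees at most $12$ (Corollary~\ref{cor:hodge}).
\item If the divisibility is $1$ and $n$ is $1$ or a prime, then $\Pic(\cM_\tau)_\bQ$ is \emph{independent of $m$} for $m$ large. It is dual to an explicit sum of spaces of cusp forms of half-integral weight (Theorem~\ref{thm:picard}).
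\end{itemize}
Our method does not give an explicit lower bound for $m$. By the examples of \cite{DM2}, the bound for quasi-affineness must depend on $n$.

Here is the idea of the proof. By the modularity of generating series of special cycles, reviewed in Section~\ref{sec:setup}, a linear form on $\CH^g(\cM_\tau)_\bQ$ defines a vector-valued Siegel modular form. The walls force its components to vanish at infinity to the same orders as certain theta series. We let $m$ tend to infinity, so that the finite Fourier transform in the Weil representation turns into the Fourier transform on $\bR^g$. The vanishing conditions then say that a function and its Fourier transform both have Gaussian decay, exactly at the critical rate in Hardy's uncertainty principle \cite{Hardy}. The limit is therefore a polynomial times a Gaussian. A theta construction and an orthogonality argument turn this into an exact statement for every large $m$. This is done in Section~\ref{sec:forms}, and the geometric consequences are drawn in Sections~\ref{sec:image} and~\ref{sec:picard}.

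The theta construction goes back to Weil \cite{Weil}. The expansion in derivatives of theta series in Section~\ref{sec:picard} is modelled on the Taylor expansion of Jacobi forms of Eichler--Zagier \cite{EZ}.

\subsection*{Notation}
As in \cite{Song}, we treat the two types together. We set
\[
(\tm,b,k,\varepsilon)\coloneqq
\begin{cases}
(m-1,\,20,\,11,\,1)&\text{for the $\KKK^{[m]}$-type},\\
(m+1,\,4,\,3,\,0)&\text{for the $\Kum_m$-type},
\end{cases}
\]
so that $k=1+b/2$. We write $\be(t)=e^{2\pi it}$, and $T[a]={}^ta\,T\,a$ for a symmetric matrix $T$ and a column vector $a$. On an even lattice $L$ we use the quadratic form $q(x)=-(x,x)/2$; note the sign. It induces a $(\bQ/\bZ)$-valued form on $D(L)=L^\vee/L$. For $r\ge1$, we let $D_r$ be the group $\bZ/2r\bZ$ with the form $q(\mu)=\mu^2/4r$.

\section{Setup}\label{sec:setup}

In this section we recall the description of the walls and the modularity of special cycles.

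Let $\tL$ be the Mukai lattice, the even unimodular lattice of signature $(4,b)$. Let $v\in\tL$ be a primitive vector of square $2\tm$. The second cohomology lattice of our manifolds is $\Lambda=v^\perp$. The monodromy group $\Mon(\Lambda)$ consists of the isometries that preserve the orientation of positive three-spaces and act on $D(\Lambda)$ by a sign; for the $\Kum_m$-type, this sign must equal the determinant. The components $\cM_\tau$ correspond to the $\Mon(\Lambda)$-orbits $\tau$ of primitive vectors $h\in\Lambda$ of square $2n$. See \cite[Sections 2 and 3]{Song} for these facts and their sources.

We pick $h\in\tau$ and put
\[
L\coloneqq h^\perp\subset\tL,\qquad K\coloneqq L\cap\Lambda=\inner{h,v}^\perp.
\]
Since $\tL$ is unimodular, we have $D(L)\simeq D_n$, whatever $m$ and $\tau$ are. We fix such an identification. The lattice $K$ has signature $(2,b)$, and it contains two orthogonal hyperbolic planes by Eichler's criterion. The orthogonal projection $L^\vee\to K^\vee$, $x\mapsto x_K$, is surjective, and
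\begin{equation}\label{eq:projection}
q(x_K)=q(x)+\frac{(x,v)^2}{4\tm}.
\end{equation}
Let $\Omega_h$ be the Hermitian symmetric domain of $K$, so that $\cP_\tau=\Omega_h/\Mon(\Lambda,h)$.

\begin{definition}
A vector $s\in L$ is a \emph{wall vector} if
\[
q(s_K)>0,\qquad q(s)\le\varepsilon,\qquad |(s,v)|\le\tm.
\]
The image of $\Omega_h\cap s_K^\perp$ in $\cP_\tau$ is then called a \emph{wall}.
\end{definition}

\begin{theorem}[{\cite[Section 4]{Song}, after \cite{BM,BHT,Mongardi,Yoshioka}}]\label{thm:image}
The period map identifies $\cM_\tau$ with the complement of the walls in $\cP_\tau$.
\end{theorem}

We next fix our conventions for modular forms. Let $(D,q)$ be a non-degenerate finite quadratic module of even signature, with bilinear form $\inner{\ ,\ }$. The group $\Sp_{2g}(\bZ)$ is generated by the translations $t_B\colon z\mapsto z+B$, with $B$ integral and symmetric, and by $J\colon z\mapsto-z^{-1}$. Its \emph{Weil representation} on $\bC[D^g]$ is the unitary representation given by
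\[
(\rho(t_B)f)_\eta=\be\big(\tr q(\eta)B\big)f_\eta,\qquad
(\rho(J)f)_\eta=\frac{\zeta}{|D|^{g/2}}\sum_{\eta'\in D^g}\be\Big(-\sum_i\inner{\eta_i,\eta'_i}\Big)f_{\eta'}.
\]
Here $q(\eta)$ has diagonal entries $q(\eta_i)$ and off-diagonal entries $\frac12\inner{\eta_i,\eta_j}$. The root of unity $\zeta$ depends only on $g$ and on the signature. A \emph{modular form} of weight $k$ and genus $g$ for $D$ is a holomorphic function $F$ on the Siegel upper half-space, with values in $\bC[D^g]$, such that
\begin{equation}\label{eq:modular}
F(z+B)=\rho(t_B)F(z),\qquad F(-z^{-1})=\det(z)^k\rho(J)F(z),
\end{equation}
and $F_\eta(z)=\sum_{T\ge0}c(T,\eta)\be(\tr Tz)$. The matrices $T$ with $c(T,\eta)\neq0$ are the \emph{exponents} of $F_\eta$.

Let $\Gamma=\widetilde{\operatorname{SO}}{}^+(K)$ be the group of isometries of $K$ of determinant $1$ that preserve $\Omega_h$ and act trivially on $D(K)$. Extending them by the identity on $K^\perp$, we see that $\Gamma$ is a normal subgroup of finite index in $\Mon(\Lambda,h)$. Let $\lambda$ be the class of the Hodge line bundle.

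For $\eta\in D(K)^g$ and $T\ge0$, the \emph{special cycle} $Z(T,\eta)$ on $\Omega_h/\Gamma$ is defined as follows. Take the sum, modulo $\Gamma$, of the subdomains $\Omega_h\cap w^\perp$ for all $w\in(K^\vee)^g$ of class $\eta$ with $q(w)=T$. Then multiply by $(-\lambda)^{g-\rk T}$. We push this class forward to $\cP_\tau$, divide by the degree of the covering, and keep the same notation. In particular $Z(0,0)=(-\lambda)^g$.

\begin{theorem}[Borcherds \cite{Borcherds:GKZ}, Zhang \cite{Zhang}, Bruinier--Westerholt-Raum \cite{BR}]\label{thm:kudla}
Let $1\le g\le b$, and let $\phi\colon\CH^g(\cP_\tau)_\bQ\to\bC$ be a linear form. The numbers $\phi(Z(T,\eta))$ are the Fourier coefficients of a modular form of weight $k$ and genus $g$ for $D(K)$.
\end{theorem}

We will rewrite this form in a way that is uniform in $\tau$. Let $E$ be the image of the map
\[
L^\vee\longrightarrow D_\tm\oplus D_n,\qquad x\longmapsto\big((x,v),[x]\big).
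\]
Its kernel is $K\oplus\bZ v$, so $x\mapsto x_K$ induces a surjection $\pi\colon E\to D(K)$.

\begin{lemma}\label{lemma:lift}
For $\mu\in D_\tm^g$ and $\nu\in D_n^g$, set $c(T,\mu,\nu)=\phi\big(Z(T,\pi(\mu,\nu))\big)$ if $(\mu,\nu)\in E^g$, and $c(T,\mu,\nu)=0$ otherwise. These are the Fourier coefficients of a modular form $F^\phi$ of weight $k$ and genus $g$ for $D_\tm\oplus D_n$.
\end{lemma}
\begin{proof}
Write $(v,L)=\gamma\bZ$ with $\gamma>0$. Then $|E|=[L^\vee:K\oplus\bZ v]=4n\tm/\gamma$. The kernel $H$ of $\pi$ is generated by the image of $v/\gamma$ and has order $\gamma$. By \eqref{eq:projection}, the map $\pi$ preserves the quadratic forms. Hence $H$ is isotropic and $E\subset H^\perp$. Comparing orders gives $E=H^\perp$, so $D(K)=H^\perp/H$. Pulling back a function from $H^\perp/H$ and extending it by zero commutes with $\rho(t_B)$ and $\rho(J)$, as one sees from their formulas.
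\end{proof}

We end this section with the form of Hardy's uncertainty principle that we need. The Fourier transform on $\bR^g$ is $\widehat f(\xi')=\int f(\xi)\be(-\xi\cdot\xi')\,d\xi$.

\begin{theorem}[{Bonami--Demange--Jaming \cite[Theorem 1.1]{BDJ}}]\label{thm:hardy}
Let $f\in L^2(\bR^g)$ and $M\ge0$. Suppose that
\[
\iint\frac{|f(\xi)|\,|\widehat f(\xi')|}{(1+|\xi|+|\xi'|)^M}\,e^{2\pi|\xi\cdot\xi'|}\,d\xi\,d\xi'<\infty.
\]
Then $f(\xi)=P(\xi)e^{-\pi Y[\xi]}$, where $Y$ is a real positive definite matrix and $P$ is a polynomial of degree less than $(M-g)/2$.
\end{theorem}

\section{Modular forms of large index}\label{sec:forms}

In this section we fix positive integers $g$, $k$, $n$, and $\ell$. We consider modular forms of weight $k$ and genus $g$ for $D_N\oplus D_n$, where the \emph{index} $N$ is large. The signature of this module is $2$ modulo $8$, so $\zeta$ is independent of $N$. All constants below are also independent of $N$.

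\begin{definition}
Such a form is \emph{$\ell$-admissible} if every exponent $T$ of every component $F_{\mu,\nu}$ satisfies
\begin{equation}\label{eq:admissible}
T[a]\ge\frac1{4N}\dist\Big(a\cdot\mu,\frac{2N}\ell\bZ\Big)^2\qquad\text{for all }a\in\bZ^g.
\end{equation}
\end{definition}

Our aim is the following structure theorem.

\begin{theorem}\label{thm:structure}
For $N$ large, every $\ell$-admissible form can be written as
\begin{equation}\label{eq:structure}
F_{\mu,\nu}(z)=\sum_{\alpha\in\bZ^g}\sum_{A\ge0}P_{A,\alpha,\mu,\nu}(\kappa)\,\be\Big(\tr Az+\frac{z[\kappa]}{4N}\Big),
\qquad\kappa=\mu-\frac{2N}{\ell}\alpha,
\end{equation}
for all $\mu\in\bZ^g$ and $\nu\in D_n^g$. Here $A$ has entries in $\frac1{8n\ell^2}\bZ$, and $P_{A,\alpha,\mu,\nu}$ is a polynomial of degree at most $2gk$ that depends on $\alpha$ only modulo $\ell^2$ and on $\mu$ only modulo $\ell$. Moreover, the dimension of the space of $\ell$-admissible forms is bounded independently of $N$.
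\end{theorem}

We begin with some estimates that are uniform in the representation. Choose $y_0\in(0,1]$ such that Siegel's fundamental domain lies in $\{\Im z\ge y_0I\}$. Choose a compact neighborhood $\cC$ of the set $\{X+iy_0I: |X_{ij}|\le\frac12\}$ in the upper half-space. We write $|\cdot|$ for the standard Hermitian norm on $\bC[(D_N\oplus D_n)^g]$; Hermitian products are linear in the first variable. Put
\[
\|F\|^2\coloneqq\int_\cC|F(z)|^2,\qquad
\sigma_F(y)\coloneqq\sup_{\Im z\ge yI}|F(z)|.
\]
The supremum is finite because the Fourier series converges absolutely and its exponents are semipositive.

\begin{lemma}\label{lemma:estimates}
There are constants $C$ and $t_0$ such that the following holds for every modular form $F$ and every $y\in(0,1]$.
\begin{itemize}
\item[(i)] We have $\sigma_F(y)\le y^{-gk}\sigma_F(y_0)\le Cy^{-gk}\|F\|$.
\item[(ii)] Let $G$ be the vector formed by some of the components of $F$. If all exponents of $G$ have trace at least $t$, then $|G(z)|\le e^{-2\pi ty}\sigma_F(y)$ for $\Im z\ge2yI$.
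\item[(iii)] If all exponents of $F$ have trace greater than $t_0$, then $F=0$.
\end{itemize}
\end{lemma}
\begin{proof}
For $X$ real and $Y\ge0$, the function $w\mapsto F(X+iyI+wY)$ is bounded and holomorphic on $\Im w\ge0$. By the Phragmén--Lindelöf principle, $\sigma_F(y)$ is therefore the supremum of $|F|$ on $\Im z=yI$.

Move such a point $z$ into the fundamental domain by a matrix with lower blocks $c$ and $d$. If $c$ has rank $r$, then $|\det(cz+d)|$ is at least the determinant of $\Im z$ on some sublattice of rank $r$ of $\bZ^g$. Thus $|\det(cz+d)|\ge y^r\ge y^g$. Since $\rho$ is unitary, this proves the first inequality in (i). The second follows from the mean value inequality, because $|F|$ is invariant under integral translations.

For (ii), the function $w\mapsto\be(-tw)G(z-iyI+wI)$ is bounded and holomorphic on $\Im w\ge0$. Its norm is at most $\sigma_F(y)$ on the real axis, hence also at $w=iy$.

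If all exponents of $F$ have trace at least $t$, then (i) and (ii) give
\[
\sigma_F(y_0)\le e^{-\pi ty_0}(y_0/2)^{-gk}\sigma_F(y_0).
\]
This proves (iii).
\end{proof}

We now introduce the space in which we will take limits. For a Schwartz function $\varphi$ on $\bR^g$ and $\alpha,\beta\in\bZ^g$, define $\theta_{\alpha,\beta}(\varphi)\in\bC[D_N^g]$ by
\[
\theta_{\alpha,\beta}(\varphi)_\mu\coloneqq(2N)^{-g/4}\sum_{\substack{p\in\bZ^g\\p\equiv\mu\ (2N)}}
\varphi\Big(\frac{p-2N\alpha/\ell}{\sqrt{2N}}\Big)\be\Big(\frac{\beta\cdot p}\ell\Big).
\]
This vector depends on $\alpha$ and $\beta$ only modulo $\ell^2$. Comparison with a Riemann sum shows that its norm tends to $\|\varphi\|_{L^2}$ as $N\to\infty$. The norm is also bounded uniformly in $N$ by a Schwartz seminorm of $\varphi$.

Let $(\cF f)_\mu=(2N)^{-g/2}\sum_{\mu'}\be(-\mu\cdot\mu'/2N)f_{\mu'}$ be the finite Fourier transform. Expanding the square and applying Poisson summation, respectively, we obtain
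\begin{equation}\label{eq:theta}
\begin{aligned}
\be\big(B[\mu]/4N\big)\,\theta_{\alpha,\beta}(\varphi)_\mu
&=\be\big(-NB[\alpha]/\ell^2\big)\,\theta_{\alpha,\beta+B\alpha}\big(\be(B[\xi]/2)\varphi\big)_\mu,\\
\cF\theta_{\alpha,\beta}(\varphi)
&=\be\big(2N\alpha\cdot\beta/\ell^2\big)\,\theta_{\beta,-\alpha}(\widehat\varphi).
\end{aligned}
\end{equation}

Let $\cS$ be the space of families $\varphi=(\varphi_{\alpha,\beta,\nu})$ of Schwartz functions, indexed by $\alpha,\beta\in(\bZ/\ell^2\bZ)^g$ and $\nu\in D_n^g$. We give it the $L^2$-product and define
\[
\Theta_N\colon\cS\longrightarrow\bC[(D_N\oplus D_n)^g],\qquad
(\Theta_N\varphi)_{\mu,\nu}=\sum_{\alpha,\beta}\theta_{\alpha,\beta}(\varphi_{\alpha,\beta,\nu})_\mu.
\]
The formulas \eqref{eq:theta} define unitary automorphisms $\omega(t_B)$ and $\omega(J)$ of $\cS$ with
\[
\rho(t_B)\Theta_N=\Theta_N\omega(t_B),\qquad\rho(J)\Theta_N=\Theta_N\omega(J).
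\]
These operators depend on $N$ only modulo $\ell^2$, so from now on we keep $N$ in one residue class. The operator $\omega(J)$ is the Fourier transform followed by a constant unitary matrix. If $B$ is divisible by $4n\ell^2$, then $\omega(t_B)$ is multiplication by $\be(B[\xi]/2)$.

Let $\cU$ be the space of functions $u$ from the upper half-space to $\cS$ that satisfy \eqref{eq:modular} with $\omega$ in place of $\rho$, and have a convergent expansion
\begin{equation}\label{eq:u}
u(z)(\xi)=\be\big(z[\xi]/2\big)\sum_{A\ge0}c_A(\xi)\,\be(\tr Az),
\end{equation}
where $A$ has entries in $\frac1{8n\ell^2}\bZ$ and the components of $c_A$ are polynomials of degree at most $2gk$. The main step is the following compactness result.

\begin{proposition}\label{prop:limit}
Suppose that we are given an $\ell$-admissible form $F_N$ with $\|F_N\|=1$ for infinitely many $N$. After passing to a subsequence, there is a non-zero $u\in\cU$ such that
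\begin{equation}\label{eq:limit}
\inner{F_N(z),\Theta_N\varphi}\longrightarrow\inner{u(z),\varphi}
\qquad\text{for all $z$ and all $\varphi\in\cS$}.
\end{equation}
\end{proposition}
\begin{proof}
\textbf{Step 1: existence of a limit.}
By Lemma~\ref{lemma:estimates}(i), the left side of \eqref{eq:limit} is a locally bounded sequence of holomorphic functions of $z$. By Montel's theorem and a diagonal argument, we may assume that it converges for all $\varphi$ in a countable subset of $\cS$ that is dense in $L^2$. Since $\limsup|\Theta_N\varphi|=O(\|\varphi\|_{L^2})$, it then converges for every $\varphi\in\cS$. The limit defines a holomorphic function $u$ with values in the $L^2$-completion of $\cS$, and
\begin{equation}\label{eq:growth}
\|u(z)\|_{L^2}=O(y^{-gk})\qquad\text{for }\Im z\ge yI,\quad 0<y\le1.
\end{equation}
As $\Theta_N$ intertwines the unitary operators $\omega$ and $\rho$, the function $u$ satisfies \eqref{eq:modular} for $\omega$.

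\medskip
\noindent\textbf{Step 2: the limit is not zero.}
Suppose that $u=0$. We show that $|F_N(z)|\to0$ for every $z$. By dominated convergence, this contradicts $\|F_N\|=1$.

Fix $z$ and put $z'=-z^{-1}$. Let $\chi\colon\bR^g\to[0,1]$ be smooth, compactly supported, and equal to $1$ on $[-R,R]^g$. Let $\chi_N$ be the operator that multiplies the component of index $(\mu,\nu)$ by
\[
\sum_{\alpha\in\bZ^g}\chi\Big(\frac{\mu-2N\alpha/\ell}{\sqrt{2N}}\Big).
\]
For $N$ large this number lies in $[0,1]$. If it is not $1$, some coordinate of $\mu$ is at distance more than $R\sqrt{2N}$ from $\frac{2N}\ell\bZ$. By \eqref{eq:admissible}, the exponents of that component then have trace at least $R^2/2$. So Lemma~\ref{lemma:estimates} shows that $(1-\chi_N)F_N(z)$ and $(1-\chi_N)F_N(z')$ have norm $O(e^{-cR^2})$. Here $c>0$ and the implied constant are independent of $R$ and $N$.

Since $F_N(z)=\det(z)^{-k}\rho(J)^{-1}F_N(z')$, it is now enough to prove that $\chi_N\rho(J)^{-1}\chi_NF_N(z')\to0$ for each fixed $R$. The operator $\rho(J)$ is the tensor product of $\cF$ and a unitary matrix acting on the index $\nu$. We may therefore fix $\nu$, put $f=(F_N(z')_{\mu,\nu})_\mu$, and prove that $\chi_N\cF^{-1}\chi_Nf\to0$.

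The only indices that matter are $\mu=2N\beta/\ell+\sqrt{2N}\xi'$, with $\beta\in\bZ^g$ and $\xi'$ in the support of $\chi$. There are $O(N^{g/2})$ of them modulo $2N$. For such an index, the definitions give
\[
(\cF^{-1}\chi_Nf)_\mu=(2N)^{-g/4}\sum_{\alpha\in\{0,\dots,\ell-1\}^g}
\be\Big(\frac{\sqrt{2N}\,\alpha\cdot\xi'}\ell\Big)
\inner{f,\theta_{\alpha,-\beta}\big(\chi(\xi)\be(-\xi\cdot\xi')\big)}.
\]
The products on the right tend to $0$ because $u=0$. They are equicontinuous in $\xi'$, so the convergence is uniform on the support of $\chi$. Each relevant component is thus $o(N^{-g/4})$, uniformly, and the norm tends to $0$.

\medskip
\noindent\textbf{Step 3: the exponents are semipositive.}
Put $w(z)(\xi)=\be(-z[\xi]/2)\,u(z)(\xi)$. This is a holomorphic function of $z$ with locally square integrable values. It is invariant under translations by matrices divisible by $4n\ell^2$. Hence
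\[
w(z)=\sum_Ac_A\,\be(\tr Az),
\]
where $A$ has entries in $\frac1{8n\ell^2}\bZ$ and $c_A$ is locally square integrable. Suppose that $A[a]<0$ for some $a\in\bZ^g$. We claim that $c_A=0$.

Fix $\alpha,\beta,\nu$ and a smooth compactly supported function $\varphi$. With $\kappa=p-2N\alpha/\ell$, consider
\[
G_N(z)=(2N)^{-g/4}\sum_{p\in\bZ^g}F_N(z)_{p,\nu}\,
\be\Big(-\frac{z[\kappa]}{4N}-\frac{\beta\cdot p}\ell\Big)\,
\overline{\varphi\big(\kappa/\sqrt{2N}\big)}.
\]
These functions are holomorphic and locally uniformly bounded, and they have the same periods as $w$. By \eqref{eq:limit}, they converge to $\inner{w(z)_{\alpha,\beta,\nu},\varphi}$, so their Fourier coefficients converge too.

The exponents of $G_N$ have the form $T-\kappa\,{}^t\kappa/4N$, where $T$ is an exponent of $(F_N)_{p,\nu}$ and $|\kappa|=O(\sqrt N)$. For $N$ large we have $|a\cdot\kappa|\le N/\ell$, so the distance from $a\cdot p$ to $\frac{2N}\ell\bZ$ is $|a\cdot\kappa|$. Then \eqref{eq:admissible} gives $(T-\kappa\,{}^t\kappa/4N)[a]\ge0$. Thus $A$ is not an exponent of $G_N$ for $N$ large, which proves the claim.

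\medskip
\noindent\textbf{Step 4: the coefficients are polynomials.}
Computing $c_A$ as an integral over $\Im z=yI$ and using \eqref{eq:growth}, we get
\[
\big\|e^{-\pi y|\xi|^2}c_A\big\|_{L^2}=O\big(y^{-gk}e^{2\pi y\tr A}\big).
\]
Take $y=(R^2+\tr A)^{-1}$ with $R\ge1$. It follows that the $L^2$-norm of $c_A$ on the ball of radius $R$ is $O\big((R^2+\tr A)^{gk}\big)$. By Step~3 we may sum over $A\ge0$. For every $Y>0$, the $L^2$-norm of $w(iY)$ on that ball is therefore $O_Y(R^{2gk})$.

Let $f$ be a non-zero component of $u(iY)$. By the transformation law for $J$, the function $\widehat f$ is a linear combination of the components of $u(iY^{-1})$. Hence both
\begin{equation}\label{eq:gaussian}
e^{\pi Y[\xi]}f(\xi)\qquad\text{and}\qquad e^{\pi Y^{-1}[\xi]}\widehat f(\xi)
\end{equation}
have $L^2$-norm $O(R^{2gk})$, and so $L^1$-norm $O(R^{2gk+g/2})$, on the ball of radius $R$. Since $2|\xi\cdot\xi'|\le Y[\xi]+Y^{-1}[\xi']$, Theorem~\ref{thm:hardy} applies with $M=4gk+g+2$. We get $f=Pe^{-\pi Y'[\xi]}$ with $\deg P\le2gk$. The polynomial growth of the functions \eqref{eq:gaussian} forces $Y'\ge Y$ and $Y'^{-1}\ge Y^{-1}$, so $Y'=Y$.

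Thus the components of $w(z)$ are polynomials of degree at most $2gk$ whenever $z$ is purely imaginary. By analytic continuation this holds for all $z$, and hence also for the Fourier coefficients $c_A$. So $u\in\cU$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Let $u\in\cU$. The function $z\mapsto\Theta_Nu(z)$ is holomorphic and satisfies \eqref{eq:modular}. Substituting \eqref{eq:u} in the definition of $\Theta_N$ shows that it has the form \eqref{eq:structure}. Its exponents $T=A+\kappa\,{}^t\kappa/4N$ satisfy $T[a]\ge(a\cdot\kappa)^2/4N$, so it is an $\ell$-admissible modular form.

Suppose that for infinitely many $N$, the space $\Theta_N\cU$ is strictly smaller than the space of $\ell$-admissible forms. For these $N$, choose an $\ell$-admissible form $F_N$ of norm $1$ orthogonal to $\Theta_N\cU$. Let $u$ be the limit given by Proposition~\ref{prop:limit}. Dominated convergence yields
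\[
0=\int_\cC\inner{F_N(z),\Theta_Nu(z)}\longrightarrow\int_\cC\|u(z)\|_{L^2}^2>0,
\]
a contradiction. This proves \eqref{eq:structure} for $N$ large.

By Lemma~\ref{lemma:estimates}(iii), a form is determined by its coefficients with $\tr T\le t_0$. These are determined by the polynomials $P_{A,\alpha,\mu,\nu}$ with $\tr A\le t_0$, whose number and degrees are bounded independently of $N$. This gives the bound on the dimension.
\end{proof}

\section{Geometry of the image of the period map}\label{sec:image}

We return to the moduli space $\cM_\tau$ and apply the previous section with $N=\tm$ and $\ell=2n$. Recall that $n$ is fixed. The phrase ``for $m$ large'' will mean ``for $m$ larger than a bound depending only on $n$''.

\begin{proposition}\label{prop:admissible}
Let $\phi$ be a linear form on $\CH^g(\cP_\tau)_\bQ$ that factors through $\CH^g(\cM_\tau)_\bQ$. Then the modular form $F^\phi$ is $2n$-admissible.
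\end{proposition}
\begin{proof}
Let $(\mu,\nu)\in E^g$ and $T\ge0$, and suppose that \eqref{eq:admissible} fails for some $a\in\bZ^g$. We show that $Z(T,\pi(\mu,\nu))$ is supported on the walls.

Each subdomain in this cycle is $\Omega_h\cap x_K^\perp$ for a tuple $x\in(L^\vee)^g$ with image $(\mu,\nu)$ and with $q(x_K)=T$. The vector $2n\sum a_ix_i$ lies in $L$. Subtracting a multiple of $v$, we obtain $s\in L$ with
\[
|(s,v)|=\dist(2n\,a\cdot\mu,\,2\tm\bZ)\le\tm,\qquad q(s_K)=4n^2T[a].
\]
By \eqref{eq:projection}, the failure of \eqref{eq:admissible} means exactly that $q(s)<0$.

In particular $s\neq0$. Since $v$ is primitive and $|(s,v)|\le\tm$, it follows that $s_K\ne0$. If the subdomain is non-empty, then $s_K$ is orthogonal to a positive plane in $K_\bR$, so $q(s_K)>0$. Thus $s$ is a wall vector, and its wall contains the image of the subdomain.
\end{proof}

Let $\SC^g(\cM_\tau)\subset\CH^g(\cM_\tau)_\bQ$ be the span of the special cycles. It is convenient to label them in terms of the Mukai lattice. For $A\ge0$, $\nu\in D_n^g$, and $p\in\bZ^g$, we put
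\[
Z_{A,\nu}(p)\coloneqq Z\Big(A+\frac{p\,{}^tp}{4\tm},\,\pi(p,\nu)\Big)
\]
if $(p,\nu)\in E^g$, and $Z_{A,\nu}(p)\coloneqq0$ otherwise. This cycle records the periods for which there are algebraic classes $x_1,\dots,x_g\in L^\vee$ with $[x_i]=\nu_i$, with Gram matrix $-2A$, and with degrees $(x_i,v)=p_i$.

\begin{theorem}\label{thm:cycles}
Fix $n\ge1$. Let $\cM_\tau$ be a connected component of a moduli space of polarized hyperkähler manifolds of $\KKK^{[m]}$-type or $\Kum_m$-type with a polarization of square $2n$, and let $1\le g\le b$.
\begin{itemize}
\item[(i)] The dimension of $\SC^g(\cM_\tau)$ is bounded by a constant that depends only on $n$.
\item[(ii)] Let $m$ be large. Fix $A\geq0$, $\nu$, and the class of $p$ modulo $2n$. In the range
\[
\tr A+\frac{|p|^2}{4\tm}<\frac{\tm}{16n^2},
\]
the class of $Z_{A,\nu}(p)$ in $\SC^g(\cM_\tau)$ is a polynomial in $p$ of degree at most $2gk$.
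\end{itemize}
\end{theorem}
\begin{proof}
A linear form on $\SC^g(\cM_\tau)$ extends to $\CH^g(\cM_\tau)_\bQ$. So by Proposition~\ref{prop:admissible}, the map $\phi\mapsto F^\phi$ embeds the dual of $\SC^g(\cM_\tau)_\bC$ into the space of $2n$-admissible forms of index $\tm$. This space does not depend on $\tau$, and (i) follows from Theorem~\ref{thm:structure}.

For (ii), put $T=A+p\,{}^tp/4\tm$. The number $\phi(Z_{A,\nu}(p))$ is the coefficient of $T$ in \eqref{eq:structure} for $\mu=p$. Since $\tr T<\tm/16n^2$, we have $|p|<\tm/2n$. For the same reason, $|\kappa|<\tm/2n$ for every term that contributes. As $p-\kappa=\tm\alpha/n$, only $\alpha=0$ can contribute. Therefore
\[
\phi(Z_{A,\nu}(p))=P_{A,0,p,\nu}(p),
\]
where the polynomial depends on $p$ only modulo $2n$ (and is zero if $A$ does not occur in \eqref{eq:structure}). Letting $\phi$ run through a basis of the dual of $\SC^g(\cM_\tau)$ gives (ii).
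\end{proof}

The polynomial with $A=0$ links the Hodge class to the walls given by isotropic vectors. This proves our main result.

\begin{theorem}\label{thm:quasiaffine}
For every $n\ge1$ there is an integer $m_0(n)$ with the following property. Let $m\ge m_0(n)$, and let $\cM_\tau$ be a connected component of a moduli space of polarized hyperkähler manifolds of $\KKK^{[m]}$-type or $\Kum_m$-type with a polarization of square $2n$. Then the Hodge line bundle of $\cM_\tau$ is torsion, and $\cM_\tau$ is quasi-affine. In particular, every smooth family of such polarized manifolds over a connected complete variety is isotrivial.
\end{theorem}
\begin{proof}
Apply Theorem~\ref{thm:cycles}(ii) with $g=1$, $A=0$, and $\nu=0$. For $m$ large, there is a polynomial $P$ of degree at most $2k$, with values in $\CH^1(\cM_\tau)_\bQ$, such that
\[
P(j)=Z_{0,0}(2nj)\qquad\text{for }j=0,1,\dots,2k+1.
\]
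For $j\ge1$, each component of $Z_{0,0}(2nj)$ comes from a vector $s\in L$ with $q(s)=0$ and $0<(s,v)=2nj\le\tm$. This is a wall vector, so $P(j)=0$. Having $2k+1$ roots, $P$ vanishes identically. But $P(0)=Z(0,0)=-\lambda$.

Since $\cM_\tau$ is normal, a positive power of the Hodge line bundle is therefore trivial on it. By Baily--Borel this bundle is ample on $\cP_\tau$. Hence the structure sheaf of $\cM_\tau$ is ample, that is, $\cM_\tau$ is quasi-affine. Finally, a morphism from a connected complete variety to a quasi-affine one is constant.
\end{proof}

Equivalently, for $m\ge m_0(n)$ there is a meromorphic automorphic form of positive weight on $\Omega_h$ whose zeros and poles all lie on the walls.

In small codimension, the special cycles account for all Noether--Lefschetz loci. The argument is standard.

\begin{lemma}\label{lemma:NL}
Assume that $g=1$, or that the type is $\KKK^{[m]}$ and $g\le8$. Let $W\subset K_\bQ$ be a negative definite subspace of dimension $g$. Then the image of $\Omega_h\cap W^\perp$ in $\cP_\tau$ is a rational linear combination of special cycles.
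\end{lemma}
\begin{proof}
Let $w$ be a basis of $W\cap K^\vee$, and put $T=q(w)$ and $\eta=[w]$. We claim that $\Gamma$ acts transitively on the tuples $w'$ that have these invariants and span a saturated sublattice of $K^\vee$. For $g=1$ this is Eichler's criterion, in the form proved in \cite[Section 2]{Song}.

In the other case, let $V$ and $V'$ be the preimages of the spans of $w$ and $w'$ under the projection $\tL\to K^\vee$. They are primitive sublattices of signature $(2,g)$. Since $[w]=[w']$, there is an isometry $V\to V'$ that is the identity on $K^\perp$ and induces $w\mapsto w'$. The lattice $V^\perp$ is indefinite, and its rank $22-g$ exceeds the minimal number of generators of $D(V)$ by at least $3$. By \cite[Theorem 1.14.4 and Corollary 1.13.5]{Nikulin}, the isometry extends to $\tL$, and $V^\perp$ contains a hyperbolic plane. Composing with reflections in vectors of square $\pm2$ in this plane, we can arrange that the extension lies in $\Gamma$. This proves the claim.

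So $Z(T,\eta)$ is a positive multiple of our locus, plus loci for which $W\cap K^\vee$ has a determinant of smaller absolute value. We conclude by induction on this determinant.
\end{proof}

\begin{corollary}\label{cor:hodge}
The rank of $\Pic(\cM_\tau)$ is bounded in terms of $n$ alone. For the $\KKK^{[m]}$-type and $g\le6$, so is the dimension of the space of Hodge classes in the pure part $W_{2g}H^{2g}(\cM_\tau,\bQ)$.
\end{corollary}
\begin{proof}
Bergeron--Li--Millson--Moeglin \cite{BLMM} proved that $\Pic(\cP_\tau)_\bQ$ is spanned by Heegner divisors. They also proved that, for $g<(b+1)/3$, the Hodge classes in $H^{2g}(\cP_\tau,\bQ)$ are spanned by the loci of Lemma~\ref{lemma:NL} and their products with powers of $\lambda$.

The variety $\cP_\tau$ has quotient singularities. Hence restriction to the open subset $\cM_\tau$ is surjective on rational Picard groups and on the pure parts of cohomology. By semisimplicity, it is also surjective on Hodge classes. The result follows from Lemma~\ref{lemma:NL} and Theorem~\ref{thm:cycles}(i).
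\end{proof}

\section{The stable Picard group}\label{sec:picard}

In this section, $h$ has divisibility $1$, the integer $n$ is $1$ or a prime, and $g=1$. We keep writing $N=\tm$.

For $r\in\frac12+2\bZ$, let $M_r$ be the space of modular forms of weight $r$ for the Weil representation of the metaplectic group on $\bC[D_n]$. We denote the Fourier coefficients of $f\in M_r$ by $c_f(a,\nu)$. We define a subspace $S_r^\circ\subset M_r$ as follows.
\begin{itemize}
\item For the $\Kum_m$-type, $S_r^\circ$ is the space of all cusp forms.
\item For the $\KKK^{[m]}$-type, it is the space of cusp forms with $c_f(1,0)=c_f(\frac14,n)=0$. The second condition is empty unless $n\equiv1\pmod4$.
\end{itemize}
These spaces do not depend on $m$.

\begin{theorem}\label{thm:picard}
Suppose that $n$ is $1$ or a prime and that the polarization has divisibility $1$. For $m$ large, we have
\[
\Pic(\cM_\tau)_\bC^\vee\simeq
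\begin{cases}
S^\circ_{21/2}\oplus S^\circ_{17/2}\oplus S^\circ_{13/2}\oplus S^\circ_{9/2}\oplus S^\circ_{5/2}\oplus S^\circ_{1/2}&\text{for the $\KKK^{[m]}$-type},\\
S^\circ_{5/2}\oplus S^\circ_{1/2}&\text{for the $\Kum_m$-type}.
\end{cases}
\]
\end{theorem}

We first recall the Picard group of $\cP_\tau$. Write $\tL=\Lambda_0\oplus U$ with $v$ in the hyperbolic plane $U$. By Eichler's criterion we may assume that $h\in\Lambda_0$. Then $(v,L)=\bZ$, and $\pi$ identifies $D_N\oplus D_n$ with $D(K)$.

An element of $\Mon(\Lambda,h)$ extends to an isometry of $\tL$ that fixes $h$ and sends $v$ to $\pm v$. It therefore acts on $D(K)$ by $(\mu,\nu)\mapsto(\pm\mu,\nu)$. The minus sign is realized by the reflection in a generator of $v^\perp\cap U$. Every modular form of weight $k$ satisfies $F_{-\mu,-\nu}=F_{\mu,\nu}$. We call it \emph{even} if moreover $F_{-\mu,\nu}=F_{\mu,-\nu}=F_{\mu,\nu}$.

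Since $K$ contains two hyperbolic planes, the results of \cite{Borcherds:GKZ,Bruinier,BLMM} identify the dual of $\Pic(\Omega_h/\Gamma)_\bC$, through generating series, with the space of modular forms of weight $k$ whose constant term is supported at $0\in D(K)$. We take invariants under $\Mon(\Lambda,h)$. Then $\phi\mapsto F^\phi$ identifies $\Pic(\cP_\tau)_\bC^\vee$ with the space of \emph{even} forms with this property. We must determine those for which $\phi$ vanishes on the walls.

\begin{lemma}\label{lemma:torsion}
Let $N$ be large and let $F$ be an even $2n$-admissible form. Suppose that the exponents of $F_{\mu,0}$ are at least $\mu^2/4N$ whenever $|\mu|\le N$. Then $F$ is $1$-admissible.
\end{lemma}
\begin{proof}
All even $1$-admissible forms satisfy the hypotheses. If the lemma fails, then for infinitely many $N$ we can find a form $F_N$ of norm $1$ that satisfies the hypotheses and is orthogonal to all even $1$-admissible forms. Let $u\ne0$ be a limit as in Proposition~\ref{prop:limit}, with $\ell=2n$. It is even in $\nu$.

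We will show that $u_{\alpha,\beta,\nu}=0$ whenever $2n\nmid\alpha$. Then $\Theta_Nu$ is even and $1$-admissible, hence orthogonal to $F_N$. This gives a contradiction as in the proof of Theorem~\ref{thm:structure}.

Suppose that $2n\nmid\alpha$. If $\varphi$ has compact support and $N$ is large, then $\theta_{\alpha,\beta}(\varphi)$ involves only indices $\mu$ at distance at least $N/2n$ from $2N\bZ$. The hypothesis and Lemma~\ref{lemma:estimates}(ii) therefore give
\begin{equation}\label{eq:zero}
u_{\alpha,\beta,0}=0\qquad\text{whenever }2n\nmid\alpha.
\end{equation}
By \eqref{eq:theta}, the operator $\omega(J)\omega(t_j)$ moves the index $(\alpha,\beta)$ to $(\beta+j\alpha,-\alpha)$. Applying \eqref{eq:zero} at the point $-1/(z+j)$, we obtain
\[
\sum_{\nu\in D_n}\be\Big(\frac{j\nu^2}{4n}\Big)u_{\alpha,\beta,\nu}=0
\qquad\text{whenever }2n\nmid\beta+j\alpha.
\]

Fix $z$ and $\xi$, and define a function on $\bZ/4n\bZ$ by $G(r)=\sum_{\nu^2\equiv r}u_{\alpha,\beta,\nu}(z)(\xi)$. As $n$ is $1$ or a prime, the class of $\nu^2$ modulo $4n$ determines $\nu$ up to sign. So it suffices to prove that $G=0$. By \eqref{eq:zero}, the support of $G$ consists of non-zero squares.

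Let $p$ be a prime dividing the order of $\alpha$ in $\bZ/2n\bZ$. We have just seen that the Fourier transform of $G$ is supported in one residue class modulo $p$. Hence the support of $G$ is invariant under translation by $4n/p$. There are three cases.
\begin{itemize}
\item If $p=n$ is odd, every class modulo $4$ contains a non-square modulo $n$.
\item If $p=2$ and $n$ is odd, $r$ and $r+2n$ cannot both be squares modulo $4$.
\item If $p=n=2$, the non-zero squares modulo $8$ are $1$ and $4$, and their translates are $5$ and $0$.
\end{itemize}
In each case the support of $G$ is empty.
\end{proof}

Let $\vartheta_\mu(z)=\sum_{p\equiv\mu\,(2N)}\be(p^2z/4N)$ be the theta series of weight $\frac12$ for $D_N$, and let $\partial=\frac1{2\pi i}\frac d{dz}$. For $f\in M_{k-1/2-2j}$, the Rankin--Cohen bracket
\[
[\vartheta,f]_j=\sum_{i=0}^j(-1)^i\binom{j-1/2}{j-i}\binom{k-3/2-j}{i}\,\partial^i\vartheta\otimes\partial^{j-i}f
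\]
is an even $1$-admissible form of weight $k$. The coefficient of $\partial^j\vartheta\otimes f$ in it is not zero. We put $j_0=(k-1)/2$.

\begin{lemma}\label{lemma:brackets}
For $N$ large, every even $1$-admissible form can be written uniquely as $\sum_{j=0}^{j_0}[\vartheta,f_j]_j$ with $f_j\in M_{k-1/2-2j}$.
\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:structure} with $\ell=1$. Averaging over $\mu\mapsto-\mu$ removes the odd parts of the polynomials. We get $F=\sum_{j\le d}\partial^j\vartheta\otimes f'_j$ for some $d\le k$, where the $f'_j$ are holomorphic Fourier series with non-negative exponents.

If $N\ge d$, the series $\vartheta_0,\dots,\vartheta_d$ have distinct leading exponents. So $\vartheta,\partial\vartheta,\dots,\partial^d\vartheta$ are linearly independent over the meromorphic functions. Modulo lower derivatives, $\partial^d\vartheta$ transforms like a modular form of weight $\frac12+2d$. Comparing top coefficients in the transformation law of $F$ thus gives $f'_d\in M_{k-1/2-2d}$.

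This space is zero if $d>j_0$, since the weight is then negative. Otherwise we subtract a multiple of $[\vartheta,f'_d]_d$ and use induction on $d$. Uniqueness follows from the same linear independence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:picard}]
Let $\phi$ vanish on the walls. The form $F^\phi$ is even, and it is $2n$-admissible by Proposition~\ref{prop:admissible}. If $|\mu|\le N$ and $t<\mu^2/4N$, every component of $Z(t,(\mu,0))$ comes from a vector $s\in L$ with $(s,v)=\mu$ and $q(s)<0$, so it is a wall. Hence Lemmas~\ref{lemma:torsion} and~\ref{lemma:brackets} apply, and $F^\phi=\sum_j[\vartheta,f_j]_j$.

The Fourier coefficients of any such sum of brackets are
\begin{equation}\label{eq:coefficients}
c(t,\mu,\nu)=\sum_{\substack{p\equiv\mu\,(2N)\\a=t-p^2/4N}}R_{a,\nu}\Big(\frac{p^2}{4N}\Big),
\qquad R_{a,\nu}(X)=\sum_{j=0}^{j_0}c_{f_j}(a,\nu)\,Q_j(X,a),
\end{equation}
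where $Q_j(X,a)$ has degree exactly $j$ in $X$ for every $a$. In particular, $R_{a,\nu}=0$ if and only if $c_{f_j}(a,\nu)=0$ for all $j$.

Let $(a,\nu)$ be $(0,0)$ or, for the $\KKK^{[m]}$-type, one of $(1,0)$ and $(\frac14,n)$. Let $1\le p\le j_0+1$. If $x\in L^\vee$ has class $\nu$, with $q(x)=a$ and $(x,v)=p$, then $x$ or $2x$ is a wall vector. So $\phi(Z_{a,\nu}(p))=0$. For $N$ large, the sum \eqref{eq:coefficients} for this coefficient has the single term $R_{a,\nu}(p^2/4N)$. Thus $R_{a,\nu}$ has $j_0+1$ roots and vanishes. As $0$ is the only isotropic element of $D_n$, this shows that $f_j\in S^\circ_{k-1/2-2j}$ for all $j$.

Conversely, take $f_j\in S^\circ_{k-1/2-2j}$. Then $\sum_j[\vartheta,f_j]_j$ is an even cusp form, so it equals $F^\phi$ for a unique $\phi\in\Pic(\cP_\tau)_\bC^\vee$. We must show that $\phi$ vanishes on the wall of any wall vector $s$. By Eichler's criterion and Möbius inversion, this wall is a linear combination of divisors $Z(t,(\mu,\nu))$ for which there is an integer $r\ge1$ with
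\[
r^2t=q(s_K),\qquad r\mu\equiv(s,v)\pmod{2N},\qquad r\nu=0.
\]
Suppose that $\phi$ is non-zero on one of them. By \eqref{eq:coefficients}, there is $p\equiv\mu\pmod{2N}$ such that $c_{f_j}(a,\nu)\ne0$ for some $j$, where $a=t-p^2/4N$. We have $a>0$ because $f_j$ is a cusp form. Since $(s,v)\equiv rp\pmod{2N}$ and $|(s,v)|\le N$, we have $|(s,v)|\le|rp|$. Therefore
\[
\varepsilon\ge q(s)=r^2t-\frac{(s,v)^2}{4N}\ge r^2a>0.
\]
As $a\equiv q(\nu)\pmod\bZ$ and $r\nu=0$, both $r^2a$ and $2ra$ are integers. It follows that $\varepsilon=1$, $r^2a=1$, and $r\le2$. So the type is $\KKK^{[m]}$, and $(a,\nu)$ is $(1,0)$ or $(\frac14,n)$. This contradicts the definition of $S_r^\circ$.
\end{proof}

We conclude with the case of square $2$, which generalizes double planes and double EPW sextics.

\begin{corollary}
For $m$ large, the moduli space of polarized manifolds of $\KKK^{[m]}$-type with square $2$ and divisibility $1$ is a quasi-affine variety with $\Pic(\cM_\tau)_\bQ=0$. Equivalently, the walls span $\Pic(\cP_\tau)_\bQ$.
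\end{corollary}
\begin{proof}
Let $f=(f_0,f_1)\in S_r^\circ$ with $r\le21/2$, and let $(\vartheta_0,\vartheta_1)$ be the theta series for $D_1$. The exponents of $f_0$ are at least $2$, and those of $f_1$ are at least $5/4$. So $f_0\vartheta_1-f_1\vartheta_0$ is a scalar modular form with a character, of weight at most $11$, that vanishes to order at least $5/4>11/12$ at infinity. It is zero by the valence formula.

Since $\vartheta_0$ and $\vartheta_1$ have no common zero, $f$ is the product of $(\vartheta_0,\vartheta_1)$ with a cusp form for $\operatorname{SL}_2(\bZ)$ of weight at most $10$. Hence $f=0$, and Theorems~\ref{thm:quasiaffine} and~\ref{thm:picard} give the result.
\end{proof}

\begin{thebibliography}{BKPS98}

\bibitem[BHT15]{BHT} A.~Bayer, B.~Hassett, and Y.~Tschinkel, \emph{Mori cones of holomorphic symplectic varieties of K3 type}, Ann. Sci. Éc. Norm. Supér. \textbf{48} (2015), 941--950.

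\bibitem[BM14]{BM} A.~Bayer and E.~Macrì, \emph{MMP for moduli of sheaves on K3s via wall-crossing: nef and movable cones, Lagrangian fibrations}, Invent. Math. \textbf{198} (2014), 505--590.

\bibitem[BLMM17]{BLMM} N.~Bergeron, Z.~Li, J.~Millson, and C.~Moeglin, \emph{The Noether--Lefschetz conjecture and generalizations}, Invent. Math. \textbf{208} (2017), 501--552.

\bibitem[BDJ03]{BDJ} A.~Bonami, B.~Demange, and P.~Jaming, \emph{Hermite functions and uncertainty principles for the Fourier and the windowed Fourier transforms}, Rev. Mat. Iberoamericana \textbf{19} (2003), 23--55.

\bibitem[Bor99]{Borcherds:GKZ} R.~Borcherds, \emph{The Gross--Kohnen--Zagier theorem in higher dimensions}, Duke Math. J. \textbf{97} (1999), 219--233.

\bibitem[BKPS98]{BKPS} R.~Borcherds, L.~Katzarkov, T.~Pantev, and N.~Shepherd-Barron, \emph{Families of K3 surfaces}, J. Algebraic Geom. \textbf{7} (1998), 183--193.

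\bibitem[Bru02a]{Bruinier} J.~H.~Bruinier, \emph{Borcherds products on $\mathrm O(2,l)$ and Chern classes of Heegner divisors}, Lecture Notes in Math. 1780, Springer, 2002.

\bibitem[Bru02b]{Bruinier:rank} J.~H.~Bruinier, \emph{On the rank of Picard groups of modular varieties attached to orthogonal groups}, Compositio Math. \textbf{133} (2002), 49--63.

\bibitem[BWR15]{BR} J.~H.~Bruinier and M.~Westerholt-Raum, \emph{Kudla's modularity conjecture and formal Fourier--Jacobi series}, Forum Math. Pi \textbf{3} (2015), e7.

\bibitem[DM19]{DM1} O.~Debarre and E.~Macrì, \emph{On the period map for polarized hyperkähler fourfolds}, Int. Math. Res. Not. (2019), 6887--6923.

\bibitem[DM21]{DM2} O.~Debarre and E.~Macrì, \emph{Complete curves in the moduli space of polarized K3 surfaces and hyper-Kähler manifolds}, arXiv:2108.00429.

\bibitem[EZ85]{EZ} M.~Eichler and D.~Zagier, \emph{The theory of Jacobi forms}, Progr. Math. 55, Birkhäuser, 1985.

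\bibitem[Har33]{Hardy} G.~H.~Hardy, \emph{A theorem concerning Fourier transforms}, J. London Math. Soc. \textbf{8} (1933), 227--231.

\bibitem[Mar11]{Markman} E.~Markman, \emph{A survey of Torelli and monodromy results for holomorphic-symplectic varieties}, Complex and differential geometry, Springer Proc. Math. 8, 2011, 257--322.

\bibitem[Mon15]{Mongardi} G.~Mongardi, \emph{A note on the Kähler and Mori cones of hyperkähler manifolds}, Asian J. Math. \textbf{19} (2015), 583--591.

\bibitem[Nik79]{Nikulin} V.~V.~Nikulin, \emph{Integral symmetric bilinear forms and some of their geometric applications}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{43} (1979), 111--177.

\bibitem[Son21]{Song} J.~Song, \emph{On the image of the period map for polarized hyperkähler manifolds}, arXiv preprint, 2021.

\bibitem[Wei64]{Weil} A.~Weil, \emph{Sur certains groupes d'opérateurs unitaires}, Acta Math. \textbf{111} (1964), 143--211.

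\bibitem[Yos16]{Yoshioka} K.~Yoshioka, \emph{Bridgeland's stability and the positive cone of the moduli spaces of stable objects on an abelian surface}, Adv. Stud. Pure Math. \textbf{69} (2016), 473--537.

\bibitem[Zha09]{Zhang} W.~Zhang, \emph{Modularity of generating functions of special cycles on Shimura varieties}, Ph.D. thesis, Columbia University, 2009.

\end{thebibliography}
\end{document}
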